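# Explicit bounds for finite subgroups of Cremona groups and for pluricanonical maps in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, every finite subgroup of the Cremona group of rank $n$ has a normal abelian subgroup of index at most $2^{2^{18n^2}}$. Every finite subgroup of $\mathrm{Cr}_n(\mathbb Q)$ has order at most $2^{2^{16n^2}}$. We deduce these results from an explicit lower bound for Seshadri constants of Weil divisors on varieties with canonical singularities. The same bound makes the theorem of Hacon–McKernan, Takayama and Tsuji on pluricanonical maps effective in every dimension, with a doubly exponential constant.

## 1. Introduction

### Known results

The finite simple non-abelian subgroups of $\mathrm{Cr}_3(\mathbb C)$ were classified by Prokhorov [Pr1], and those of $\mathrm{Cr}_3(\mathbb R)$ by Cheltsov, Pinardin and Prokhorov [CPP]. In higher rank, the first step towards such a classification is to bound the orders of the groups that can occur.

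Serre [Se] asked whether finite subgroups of $\mathrm{Cr}_n$ satisfy analogues of the theorems of Jordan and Minkowski for $\mathrm{GL}_n$. They do, by work of Prokhorov and Shramov [PS1, PS2] and Birkar's boundedness theorem [Bi2]. These proofs give no value for the constants.

Explicit constants are known for $n\le3$. The Jordan constant of $\mathrm{Cr}_2(\mathbb C)$ is $7200$ [Ya], that of $\mathrm{Cr}_3(\mathbb C)$ is bounded in [PS3], and Zaitsev [Za] recently bounded the finite subgroups of $\mathrm{Cr}_3(\mathbb Q)$. The general problem is recorded as open in [Mo, §8]. There are explicit results on $p$-groups in all dimensions (see [Hau] and its references). They do not bound, for instance, the primes $p$ with $\mathrm{PSL}_2(\mathbf F_p)\subset\mathrm{Cr}_4(\mathbb C)$.

The situation for pluricanonical maps is similar. Hacon–McKernan [HM], Takayama [Ta] and Tsuji [Ts] proved that there is a number $r_n$ such that $|mK_X|$ is birational for all $m\ge r_n$ and all smooth projective $n$-folds of general type. Birkar proved the analogues for Fano and polarised Calabi–Yau varieties [Bi1, Bi3].

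In dimension three, $r_3\le57$ [Ch], and a recent preprint gives the sharp volume bound $1/420$ [BDY]. For $n\ge4$ no explicit bound on $r_n$ was known (see [CL]). The available bounds need extra hypotheses, such as a Cartier canonical class on a minimal model [Han] or a canonical image of dimension at least $n-1$ [CEW]. Esser, Totaro and Wang [ETW] showed that $r_n$ grows at least doubly exponentially, and they expected doubly exponential behaviour of the optimal volume bound.

### New results

**Theorem A.** *Let $X$ be a geometrically rationally connected variety of dimension $n\ge1$ over a field $k$ of characteristic zero. Let $G\subset\mathrm{Bir}(X)$ be a finite group.*

1. *The group $G$ has a normal abelian subgroup of index at most $2^{2^{18n^2}}$. In particular, every finite simple non-abelian subgroup of $\mathrm{Cr}_n(k)$ has order at most $2^{2^{18n^2}}$.*
2. *If the algebraic closure of $\mathbb Q$ in $k$ has finite degree $\kappa$, then $|G|\le 2^{2^{16n^2}}\kappa^{4n}$.*

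The geometric input is the next theorem. Put
$$c_n=(2n+5)^{(100\,n^3\,2^n)^n},\qquad\text{so that}\qquad c_n\le 2^{2^{10n^2}}.$$

**Theorem B.** *Let $X$ be a complex projective variety of dimension $n\ge 1$ with canonical singularities. Let $L$ be an ample $\mathbb Q$-Cartier integral Weil divisor, and let $a\ge1$ be such that $aL+K_X$ and $aL-K_X$ are pseudo-effective. Then the Seshadri constant of $L$ at a very general point is at least $1/(ac_n)$. Consequently $L^n\ge(ac_n)^{-n}$, and $|K_X+mL|$ is birational for every integer $m>2nac_n$.*

There is no hypothesis on the Cartier index of $L$ or of $K_X$.

**Corollary C.** *In dimension $n$ over $\mathbb C$:*

1. *If $X$ is smooth projective of general type, then $\operatorname{vol}(K_X)\ge c_n^{-n}$ and $|mK_X|$ is birational for all $m\ge2nc_n+2$.*
2. *If $X$ is a weak Fano variety with canonical singularities, then $(-K_X)^n\ge c_n^{-n}$ and $|-mK_X|$ is birational for all $m\ge2nc_n$.*
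3. *If $X$ is projective with canonical singularities, $K_X\equiv0$, and $L$ is an ample Weil divisor, then $L^n\ge c_n^{-n}$ and $|K_X+mL|$ is birational for all $m>2nc_n$.*

Together with [ETW], this places $\log\log r_n$ between a linear and a quadratic function of $n$. We do not claim that our constants are optimal. For $n\le3$ the known ones are far smaller.

### Method

Proposition 5.1 bounds a Seshadri constant $\varepsilon$ from below by an inverse power of the ratio $\operatorname{vol}(L)/\varepsilon^{\dim}$. It uses a monomialisation lemma (§3) and local volumes (§4) in place of Noetherian induction in a bounded family. In §6 we construct a chain of log canonical centres on one of which this ratio is small. We then apply the proposition backwards along the chain.

Cutting down log canonical centres goes back to Angehrn–Siu [AS] and Tsuji. From Birkar [Bi1, Bi3] we take the ideas of studying centres with almost trivial canonical class and of bounding singularities on a birationally bounded model. The comparison of volumes with Seshadri constants follows Ein–Küchle–Lazarsfeld [EKL], Nakamaye and Ambro–Ito [AI]. The induction for finite groups in §7 is that of Prokhorov and Shramov.

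## 2. Conventions and quoted results

In §§3–6 we work over $\mathbb C$. We freely use Kawamata–Viehweg vanishing, the negativity lemma and adjunction [KM]. We also use the minimal model program [BCHM], including its equivariant form over non-closed fields [Pr2].

A *divisorial valuation* is a positive rational multiple of some $\operatorname{ord}_E$. Log discrepancies are denoted by $A_{X,B}$. If $w$ is a divisorial valuation of a finite extension of $\mathbb C(X)$, its restriction to $\mathbb C(X)$ is divisorial, and $A_{X,B}(w)$ and $w(D)$ refer to this restriction. Let $W\to U$ be a dominant generically finite morphism of smooth varieties. For $w$ centred on $W$, the Hurwitz formula reads
$$A_U(w)=A_W(w)+w(K_{W/U}).\tag{2.1}$$
An effective $\mathbb Q$-divisor of multiplicity at most one everywhere on a smooth variety is log canonical (lc). So for an effective $\mathbb Q$-divisor $\Gamma$ on $\mathbb P^d$,
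$$w(\Gamma)\le\deg\Gamma\cdot A_{\mathbb P^d}(w).\tag{2.2}$$

The Seshadri constant of a nef divisor is $\varepsilon(L;x)=\inf_{C\ni x}L\cdot C/\operatorname{mult}_xC$. For ample $L$ it is constant at very general points. We use the following facts from [La], for $P$ nef and $M$ nef and big on a smooth projective $d$-fold.

- The sequence $P^i\cdot M^{d-i}$ is log-concave (Khovanskii–Teissier).
- The class $tM-P$ is big if $t>d\,(P\cdot M^{d-1})/M^d$ (Siu).
- If $\varepsilon(M;x)\ge1$, then $M^d\ge1$ and $\operatorname{mult}_xD\le D\cdot M^{d-1}$ for every effective $D$.

An *lc centre* of $(X,D)$ is the centre of a divisor of log discrepancy zero, where we require the pair to be lc at the generic point of that centre.

**(Q1) Subadjunction** (Kawamata; in this generality [FH, Theorem 1.2]). Let $X$ be normal and projective, and let $D\ge0$ with $K_X+D$ $\mathbb Q$-Cartier. Let $Z^\nu$ be the normalisation of an lc centre. Then $(K_X+D)|_{Z^\nu}-K_{Z^\nu}$ is $\mathbb Q$-linearly equivalent to the sum of an effective divisor and the birational push-forward of a nef divisor.

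**(Q2) Local fundamental groups** [XZ, Corollary 1.4]. Let $y$ be a closed point of a $d$-dimensional klt pair $(Y,B)$. The fundamental group of the smooth locus of the germ has order at most $d^d/\widehat{\operatorname{vol}}(y)$. Here
$$\widehat{\operatorname{vol}}(y)=\inf_v A_{Y,B}(v)^d\operatorname{vol}(v),\qquad \operatorname{vol}(v)=\lim_{m\to\infty}\frac{\dim\mathcal O_{Y,y}/\{v\ge m\}}{m^d/d!},$$
and $v$ runs over real valuations centred at $y$ with finite log discrepancy.

**(Q3) Fano varieties of large volume.** Let a finite group $G$ act on a klt Fano $n$-fold $X$ over a field $k$ of characteristic zero. If $(-K_X)^n>(n+1)^n$, then $X_{\bar k}$ is not K-semistable [Fu, Li]. Hence $\alpha_G(X)<n/(n+1)$ by [Zhu, Corollary 1.3]. In particular, there are a $G$-invariant linear system $\mathcal M\subset|-mK_X|$ over $k$ and a rational number $0<\lambda<1$ such that $(X,\frac\lambda m\mathcal M)$ is not lc.

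**(Q4) Invariant subvarieties** [PS1, Corollary 3.7 and Lemma 3.9]. Let $X\dashrightarrow X'\to S$ be a $G$-minimal model program from a smooth complex projective variety to a $G$-Mori fibre space. Let $G_1\subset G$ be a subgroup.

- If $\dim S>0$ and $G_1$ fixes a point of $S$, then $X'$ has a $G_1$-invariant rationally connected proper subvariety.
- If $X'$ has such a subvariety, then so does $X$.

## 3. Monomialisation with bounded boundary divisors

Let $\Omega$ be an algebraic closure of $K_0=\mathbb C(x_1,\dots,x_d)$. Let $v\colon\Omega^*\to\mathbb R$ be a possibly trivial valuation over $\mathbb C$ with all $v(x_i)\ge0$.

A *chart* is a smooth variety $W$ with $K_0\subset\mathbb C(W)\subset\Omega$, together with a smooth morphism $(t_1,\dots,t_r)\colon W\to\mathbb A^r$, $r\ge0$, such that:

- $v$ has a centre on $W$, and all $v(t_i)>0$;
- the $x_i$ define a morphism $h\colon W\to\mathbb A^d$ that is étale outside $\Sigma_W=\{t_1\cdots t_r=0\}$.

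We freely shrink $W$ around the centre of $v$. In particular, we assume that each $\{t_i=0\}$ is irreducible. The chart has *height at most $\beta$* if each $\operatorname{ord}_{t_i}$ restricts on $K_0$ to a multiple of some $\operatorname{ord}_E$ with $A_{\mathbb A^d}(E)\le\beta$. The degree of $h$ is not restricted.

**Lemma 3.1.** *Let $b\ge2$, and let $f\ne0$ be a polynomial of degree at most $b$. Let $K\subset\Omega$ be a finite extension of $K_0$ that is étale over $\{f\ne0\}$. Then there is a chart of height at most $b^{2^{d+2}-4}$ with $K\subset\mathbb C(W)$ and $h^{-1}\{f=0\}\subset\Sigma_W$.*

The proof is Jung's method, using only the root closest to $v$. Compare the cell decompositions in [BN].

*Proof.* Suppose that $W$ is a chart and that $K'/\mathbb C(W)$ is finite and étale outside $\Sigma_W$. By Abhyankar's lemma, for suitable $N$ the normalisation of $W$ in $K'(t_1^{1/N},\dots,t_r^{1/N})$ is a chart with coordinates $t_i^{1/N}$. Its height is no larger. So it suffices to treat $K=K_0$.

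We use induction on $d$. If $v(f)=0$, take $W=\{f\neq0\}$ and $r=0$. This covers $d=0$.

Assume $v(f)>0$. We may take $f$ squarefree and, after a linear change of coordinates, monic in $x_d$. Write $f=\prod_j(x_d-\xi_j)$. The discriminant $\delta$ is a nonzero polynomial in $x_1,\dots,x_{d-1}$ of degree at most $b^2$. Apply induction to $\delta$ and the splitting field of $f$. We obtain a chart $(W',t)$ in dimension $d-1$, of height at most $b^{2^{d+2}-8}$. On it the $\xi_j$ are regular, and each difference $\xi_i-\xi_j$ with $i\neq j$ is a unit times a monomial in $t$.

*The cone.* Number the roots so that $v(x_d-\xi_1)$ is maximal. Put $y=x_d-\xi_1$, so that $v(y)>0$. For $j\ge2$ write
$$\delta_j=\xi_j-\xi_1=(\text{unit})\cdot t^{\gamma_j}.$$
The vectors $\gamma_j$ are totally ordered for the componentwise order (as in [BM, Lemma 4.7]). Indeed, suppose that $\gamma_i$ and $\gamma_j$ are incomparable. Dividing $\delta_i-\delta_j$ by the greatest common monomial factor of its two terms gives a function that vanishes at the centre of $v$ and is divisible by no $t_l$. This is impossible, since $\delta_i-\delta_j$ is a unit times a monomial.

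Let $\gamma^-$ be the largest among $0$ and the $\gamma_j$ with $v(\delta_j)<v(y)$. Let $\gamma^+$ be the smallest $\gamma_j$ with $v(\delta_j)\ge v(y)$, if there is one. In that case $\gamma^-\le\gamma^+$ and $\gamma^-\ne\gamma^+$. Consider
$$\sigma=\{(p,m)\in\mathbb R_{\ge0}^r\times\mathbb R:\ \langle\gamma^-,p\rangle\le m\le\langle\gamma^+,p\rangle\},$$
omitting the last inequality if $\gamma^+$ does not exist. This cone has dimension $r+1$ and contains $(v(t),v(y))$. It is generated by the vectors $(e_i,\gamma_i^\pm)$, or by the $(e_i,\gamma^-_i)$ and $(0,1)$ if $\gamma^+$ does not exist. By Carathéodory's theorem, $(v(t),v(y))$ is a nonnegative combination of $r+1$ linearly independent generators $\rho_0,\dots,\rho_r$.

*The chart.* Choose $u_0,\dots,u_r\in\Omega$ with $(t,y)=\prod_ku_k^{\rho_k}$, read coordinatewise. Then all $v(u_k)\ge0$. Pull back this monomial map $\mathbb A^{r+1}\to\mathbb A^{r+1}$ along the smooth morphism $(t,y)\colon W'\times\mathbb A^1\to\mathbb A^{r+1}$. Let $W$ be the component determined by our choice of the $u_k$. Then $u\colon W\to\mathbb A^{r+1}$ is smooth, $v$ has a centre on $W$, and $W\to\mathbb A^d$ is étale where $u_0\cdots u_r\ne0$.

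If $v(\delta_j)<v(y)$, then $y/\delta_j$ is regular on $W$, and $(x_d-\xi_j)/\delta_j=y/\delta_j-1$ has value zero. If $v(\delta_j)\ge v(y)$, then $\delta_j/y$ is regular, and $(x_d-\xi_j)/y=1-\delta_j/y$ has value zero by maximality of $v(y)$. So near the centre of $v$, the polynomial $f$ is a unit times a monomial in $u$. Shrinking $W$ and discarding the $u_k$ of value zero gives a chart with $h^{-1}\{f=0\}\subset\Sigma_W$.

*The height.* If $\rho_k=(0,1)$, then $\{u_k=0\}$ dominates a component of $\{f=0\}$, which has log discrepancy $1$.

Otherwise $\rho_k=(e_i,\gamma)$, where $\gamma=0$ or $\gamma=\operatorname{ord}_{t_i}\delta_j$ for some $j$. Then $\{u_k=0\}$ dominates $\{t_i=0\}\times\mathbb A^1$, with coordinate $y/t_i^\gamma$ on $\mathbb A^1$. Hence $\operatorname{ord}_{u_k}$ restricts on $\mathbb C(W')(y)$ to a multiple of the valuation
$$w\Big(\sum a_ly^l\Big)=\min_l\,(\operatorname{ord}_{t_i}a_l+l\gamma).$$
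Write the restriction of $w$ to $\mathbb C(x_1,\dots,x_{d-1})$ as $e\cdot\operatorname{ord}_{E'}$, and put $\beta=A_{\mathbb A^{d-1}}(E')$. By (2.2) we have $2\gamma\le w(\delta)\le b^2e\beta$. By (2.1),
$$A_{\mathbb A^d}(w)=e\beta+\gamma\le b^2e\beta.$$
The group $w(K_0^*)$ lies in the value group of $\mathbb C(x_1,\dots,x_{d-1},\xi_1,\xi_j)$, where $\xi_j$ is omitted if $\gamma=0$. This field has degree at most $b^2$ over $\mathbb C(x_1,\dots,x_{d-1})$. So $w|_{K_0}=e'\operatorname{ord}_E$ with $e'\ge e/b^2$. Therefore $A_{\mathbb A^d}(E)\le b^4\beta\le b^{2^{d+2}-4}$. ∎

## 4. From log canonical thresholds to pencils

**Lemma 4.1.** *Let $(Y,B)$ be a projective klt pair of dimension $d\ge1$. Let $N$ be an ample $\mathbb Q$-Cartier integral Weil divisor such that $N-(K_Y+B)$ is ample. Let $\alpha>0$ be such that $(Y,B+\alpha\Gamma)$ is lc for every effective $\Gamma\sim_{\mathbb Q}N$. If $R\ge d^d/(\alpha^dN^d)$, then $h^0(jN)\ge2$ for some $1\le j\le(d+1)^2R^4$.*

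*Proof.* *Local indices.* We argue as in [Li, BJ, XZ]. Let $v$ be a valuation of finite log discrepancy centred at a closed point $y$, and let $t>A_{Y,B}(v)/\alpha$. For divisible $m$, the hypothesis shows that $H^0(mN)$ injects into $\mathcal O_{Y,y}/\{v\ge mt\}$. Hence $N^d\le t^d\operatorname{vol}(v)$, and so $\widehat{\operatorname{vol}}(y)\ge\alpha^dN^d$. The index-one cover of $N$ at $y$ is étale over the smooth locus. By (Q2), the Cartier index of $N$ at every point is at most $R$.

*The Hilbert function.* By vanishing, $\phi(j):=h^0(jN)$ equals $\chi(\mathcal O_Y(jN))$ for $j\ge1$. The latter is a polynomial of degree at most $d$ on each residue class modulo the global Cartier index. Thus
$$\phi(j)=\sum_\zeta p_\zeta(j)\zeta^j\qquad(j\ge1),$$
a finite sum over roots of unity, with $\deg p_\zeta\le d$.

We claim that $p_\zeta=0$ if $\zeta$ has order $e>R$. Let $y$ be a point at which $N$ has index $r$. For large $m$, both $|mrN|$ and $|(m+1)rN|$ have members avoiding $y$. Since $r<e$, one of these two degrees is not divisible by $e$. So there are finitely many homogeneous elements of $\bigoplus_jH^0(jN)$ with no common zero on $Y$, whose degrees $d_i$ are not divisible by $e$. The section ring is finite over the subalgebra they generate. Its Hilbert series therefore has denominator $\prod_i(1-z^{d_i})$ and has no pole at $\zeta^{-1}$. This proves the claim.

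There are at most $R^2$ roots of unity of order at most $R$. So $\phi$ satisfies a monic linear recurrence of order at most $\rho=(d+1)R^2$. As $\phi$ is unbounded, $\phi(j_0)\ge1$ for some $j_0\le\rho$. The function $m\mapsto\phi(mj_0)-1$ is nonnegative, unbounded and of the same form. It is therefore positive for some $m\le\rho$. ∎

## 5. The main estimate

In this section $L$ is an actual $\mathbb Q$-divisor, so its fractional part is defined.

**Proposition 5.1.** *Let $F$ be a smooth projective variety of dimension $d\ge1$, and let $L$ be a semiample and big $\mathbb Q$-divisor. Let $\Sigma$ be a reduced divisor containing the support of the fractional part of $L$. Assume:*

- *(a) $K_F+L$ is pseudo-effective;*
- *(b) $(K_F+\frac12\Sigma)\cdot L^{d-1}\le L^d$.*

*Let $\varepsilon>0$ and $\theta\ge1$ be such that $\varepsilon(L;x)\ge\varepsilon$ for very general $x$, and $L^d\le(\theta\varepsilon)^d$. Then*
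$$\varepsilon\ge\big((d+5)\theta\big)^{-48d^32^d}.$$

*Proof.* We may assume $\varepsilon\le1$. The hypotheses persist if we blow up $F$, pull back $L$, and replace $\Sigma$ by its strict transform plus the exceptional divisors. So we keep $\Sigma$ simple normal crossing. Put
$$M=L/\varepsilon,\qquad V=((d+5)\theta)^d.$$
Then $1\le M^d\le\theta^d$ and $V\ge d+5$. Conditions (a) and (b) give
$$K_F\cdot L^{d-1}\le L^d,\qquad (K_F+\Sigma)\cdot L^{d-1}\le3L^d.\tag{5.1}$$

**Step 1: a map to $\mathbb P^d$ of bounded degree.** Let $m$ be the least integer with $m\varepsilon>d+1$. Vanishing on the blow-up of a very general point shows that $K_F+\lceil mL\rceil$ generates $1$-jets there. Choose $d+1$ sections that define a dominant map to $\mathbb P^d$. Blow up $F$ so that this map is a morphism $g\colon F\to\mathbb P^d$, and put $H=g^*\mathcal O(1)$. By (5.1),
$$H\cdot M^{d-1}\le(m+3)\varepsilon M^d\le(d+5)M^d.$$
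Log-concavity gives
$$H^i\cdot M^{d-i}\le(d+5)^i\theta^d\le V\qquad(0\le i\le d).\tag{5.2}$$
In particular $\deg g\le V$.

**Step 2: the branch locus.** Let $S$ be the reduced sum of those components of $\Sigma$ and of the ramification divisor of $g$ that are not contracted by $g$. After further blow-ups, $S$ is smooth. The ramification divisor has class $K_F+(d+1)H$. Hence (5.1) and (5.2) give $S\cdot M^{d-1}\le(d+2)V$, and
$$(K_F+S+jH)\cdot M^{d-1}\le(2d+3)V\qquad(1\le j\le d).$$
So a nonzero section of $K_F+S+jH$ vanishes to order at most $(2d+3)V$ at a very general point. It follows that $h^0(K_F+S+jH)\le((2d+4)V)^d$.

Since $H^1(K_F+jH)=0$, the same bound holds for $h^0(S,K_S+jH)=\chi(S,K_S+jH)$. The $(d-1)$-st finite difference of this polynomial in $j$ is $S\cdot H^{d-1}$. Therefore
$$\deg g(S)\le S\cdot H^{d-1}\le((4d+8)V)^d\le V^{3d}=:b.$$
By purity, $\mathbb C(F)$ is étale over $\mathbb P^d\setminus g(S)$.

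Put $C=V\cdot b^{2^{d+2}-4}$. Since $12d\le V^2$, we have
$$12dVC\le V^{12d\,2^d-1}.\tag{5.3}$$
The assertion to be proved is $\varepsilon\ge V^{-48d^22^d}$. By (5.3), we may therefore assume that
$$8\varepsilon VC\le1.\tag{5.4}$$

**Step 3: a small integral polarisation.** Put
$$D=2K_F+\lceil4L\rceil,\qquad B=\tfrac12(\lceil4L\rceil-4L).$$
Then $D$ is integral and $0\le B\le\frac12\Sigma$. Choose an effective $\Lambda\sim_{\mathbb Q}2L$ such that $(F,B+\Lambda)$ is klt. We have $D\sim_{\mathbb Q}2(K_F+B+\Lambda)$. By (a), $D-2L$ is pseudo-effective, so $\operatorname{vol}(D)\ge(2\varepsilon)^d$.

Let $(Y,B_Y)$ be the log canonical model of $(F,B+\Lambda)$, which exists by [BCHM]. It is klt, and
$$A_{Y,B_Y}\ge A_{F,B+\Lambda}.\tag{5.5}$$
The push-forward $N$ of $D$ is an ample integral Weil divisor, with
$$N\sim_{\mathbb Q}2(K_Y+B_Y),\qquad N^d\ge(2\varepsilon)^d.$$

Let $P$ be the pull-back of $N$ to a common resolution $F'$ of $F$ and $Y$. By (b), $P\cdot M^{d-1}\le D\cdot M^{d-1}\le6\varepsilon M^d$. By Siu's inequality, $6d\varepsilon M-P$ is pseudo-effective. Now (5.2) gives
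$$P\cdot H^{d-1}\le6\varepsilon V.\tag{5.6}$$

Write $g'\colon F'\to\mathbb P^d$ for the induced morphism. Every nef effective $\mathbb Q$-divisor $\Gamma$ on $F'$ satisfies $\Gamma\le g'^*g'_*\Gamma$. Indeed, this holds after push-forward to the Stein factorisation of $g'$, and the negativity lemma applies. With (2.2) and (5.6), this gives
$$w(\Gamma)\le6\varepsilon V\,A_{\mathbb P^d}(w)\quad\text{for every effective }\Gamma\sim_{\mathbb Q}N.\tag{5.7}$$
In the same way, $\bar\Lambda=g_*\Lambda$ satisfies
$$w(\Lambda)\le w(\bar\Lambda)\le2\varepsilon V\,A_{\mathbb P^d}(w).\tag{5.8}$$

**Step 4: comparison of log discrepancies.** We show that every divisorial valuation $v$ of $\mathbb C(F)$ satisfies
$$A_{Y,B_Y}(v)\ge\frac1{4C}A_{\mathbb P^d}(v).\tag{5.9}$$

Choose an affine chart $\mathbb A^d\subset\mathbb P^d$ meeting the centre of $v$, and extend $v$ to $\Omega$. Apply Lemma 3.1 to $K=\mathbb C(F)$ and an equation of $g(S)$. Let $h\colon W\to\mathbb P^d$ be the resulting chart.

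Choose an effective $\Gamma_0\sim_{\mathbb Q}\frac12N$ on $Y$ with $v(\Gamma_0)=0$. Put $c=1/(2C)$. For divisorial valuations $w$ centred on $W$, define
$$\Phi(w)=A_{Y,B_Y}(w)+w(\Gamma_0)+w(\bar\Lambda)-cA_{\mathbb P^d}(w).$$
By (5.5) and (5.8),
$$\Phi(w)\ge A_{F,B}(w)-cA_{\mathbb P^d}(w).\tag{5.10}$$

Since $K_Y\sim_{\mathbb Q}\Gamma_0-B_Y$, there is a rational $l$-canonical form $\omega$ with $\operatorname{div}_Y\omega=l(\Gamma_0-B_Y)$. By the definition of log discrepancy and (2.1),
$$A_{Y,B_Y}(w)+w(\Gamma_0)=A_W(w)+\tfrac1l\,w(\operatorname{div}_W\omega).$$
Consequently $\Phi(w)=(1-c)A_{W,\Sigma_W}(w)+w(\Xi)$, where
$$\Xi=\tfrac1l\operatorname{div}_W\omega+h^*\bar\Lambda-cK_{W/\mathbb P^d}+(1-c)\Sigma_W.$$

We check that $\Xi$ is effective. Let $E$ be a prime divisor on $W$.

*Case $E\subset\Sigma_W$.* Write $\operatorname{ord}_E|_{\mathbb C(F)}=e\cdot\operatorname{ord}_{E_1}$. Since $B\le\frac12\Sigma$ and $(F,\Sigma)$ is lc, we have $A_{F,B}\ge\frac12A_F$. Hence $A_{F,B}(\operatorname{ord}_E)\ge e/2$. The ramification index of $E_1$ over $\mathbb C(\mathbb P^d)$ is at most $\deg g\le V$. So the height bound gives $A_{\mathbb P^d}(\operatorname{ord}_E)\le eC$. By (5.10), $\operatorname{ord}_E\Xi=\Phi(\operatorname{ord}_E)\ge0$.

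*Case $E\not\subset\Sigma_W$.* Then $h$ is étale at the generic point of $E$, and $E$ dominates a divisor not contained in $g(S)$. So $A_{\mathbb P^d}(\operatorname{ord}_E)=1$, and the centre of $\operatorname{ord}_E$ on $F$ is a divisor not contained in $\Sigma$. By (5.10), $\Phi(\operatorname{ord}_E)\ge1-c$. Again $\operatorname{ord}_E\Xi\ge0$.

As $(W,\Sigma_W)$ is lc, it follows that $\Phi(v)\ge0$. By (5.8), $A_{Y,B_Y}(v)\ge(c-2\varepsilon V)A_{\mathbb P^d}(v)$. Now (5.4) gives (5.9).

**Step 5: conclusion.** By (5.7) and (5.9), Lemma 4.1 applies to $(Y,B_Y)$ and $N$, with
$$\alpha=\frac1{24\varepsilon VC},\qquad R=(12dVC)^d.$$
Note that $R$ does not depend on $\varepsilon$. We obtain a pencil in $|jN|$ with $j\le(d+1)^2R^4$. Its member through a general point has a component whose strict transform is not contracted by $g'$. Therefore, by (5.6) and (5.3),
$$1\le jP\cdot H^{d-1}\le6\varepsilon V(d+1)^2R^4\le\varepsilon(VR)^4\le\varepsilon V^{48d^22^d}.\qquad∎$$

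## 6. Proof of Theorem B and Corollary C

Let $X$, $L$ and $a$ be as in Theorem B. Let $\varepsilon$ be the Seshadri constant of $L$ at a very general point.

### Subvarieties through very general points

**Lemma 6.1.** *There is a subset $X^\circ\subset X_{\rm sm}\setminus\operatorname{Supp}L$, the complement in $X$ of countably many proper closed subsets, with the following properties.*

- *For $x\in X^\circ$ one has $\varepsilon(L;x)=\varepsilon$.*
- *If $F$ is a resolution of a subvariety meeting $X^\circ$, then $K_F+aL|_F$ is pseudo-effective.*

*Proof.* For each rational $a'>a$, remove the support of an effective divisor $\mathbb Q$-linearly equivalent to $K_X+a'L$. Then $(K_X+aL)|_F$ is pseudo-effective. It remains to arrange that $K_F-K_X|_F$ is pseudo-effective. This condition does not depend on the resolution $F$. As $X$ is canonical, we may replace $X$ by a resolution for this purpose.

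Stratifying the Hilbert schemes gives countably many smooth projective families $U\to T$ over smooth varieties, with morphisms $u\colon U\to X$, such that every subvariety of $X$ is resolved by some fibre. Remove the closure of the set of critical values of each $u$. For a fibre $F$ whose image meets the remaining set, the map $T_U|_F\to T_X|_F$ is generically surjective. The bundle $T_U|_F$ is an extension of a trivial bundle by $T_F$. A suitable subextension, again with trivial quotient, maps generically isomorphically to $T_X|_F$. The determinant of this map is a nonzero section of $K_F-K_X|_F$. ∎

The next lemma is where we use that $L$ is integral.

**Lemma 6.2.** *Let $D\sim_{\mathbb Q}tL$ be effective. Let $Z$ be an lc centre of $(X,D)$ of dimension $d\ge1$ that meets $X^\circ$. Let $F\to Z$ be a resolution, and let $\Sigma$ be the support of the fractional part of $L|_F$. Then*
$$(K_F+\tfrac12\Sigma)\cdot(L|_F)^{d-1}\le(a+t)(L|_F)^d.$$

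*Proof.* Divisors that are exceptional over $Z^\nu$ have degree zero, so we may compute on $Z^\nu$. Choose $r$ such that $rL$ is Cartier and very ample. Let $H=rL+\operatorname{div}\varphi$ be a general member of $|rL|$. Let $\pi\colon X'\to X$ be the normalisation in $\mathbb C(X)(\varphi^{1/r})$. Since $L$ is integral,
$$K_{X'}=\pi^*\big(K_X+(1-\tfrac1r)H\big).$$
The cover is étale over the generic point of $Z$. So a component $Z'$ of $\pi^{-1}(Z)$ that dominates $Z$ is an lc centre of $(X',\pi^*D)$.

The cover $Z'^\nu\to Z^\nu$ is obtained by adjoining an $r$-th root of $\varphi|_Z$. Its ramification index over a prime divisor $Q$ is $r/\gcd(r,\operatorname{ord}_Q\varphi|_Z)$. By Bertini's theorem, $H|_{Z^\nu}$ is reduced and has no component in common with $L|_{Z^\nu}$. So the index is $r$ along $H|_{Z^\nu}$, and it is at least $2$ along $\Sigma$. Thus
$$K_{Z'^\nu}\ge\pi^*\big(K_{Z^\nu}+(1-\tfrac1r)H|_{Z^\nu}+\tfrac12\Sigma\big).$$
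Apply (Q1) to $Z'$ and intersect with $\pi^*L^{d-1}$. The terms containing $H$ cancel, leaving
$$(K_{Z^\nu}+\tfrac12\Sigma)\cdot L^{d-1}\le(K_X+D)\cdot L^{d-1}\cdot Z.$$

We shrink $X^\circ$ once and for all by removing, for each rational $a'>a$, the support of an effective divisor $\mathbb Q$-linearly equivalent to $a'L-K_X$. Then $K_X\cdot L^{d-1}\cdot Z\le aL^d\cdot Z$, and the lemma follows. ∎

### A chain of centres

The following is a form of the differentiation argument of [EKL].

**Lemma 6.3.** *Let $Z$ be a projective variety of dimension $d\ge1$, let $L$ be an ample $\mathbb Q$-Cartier class, and let $\eta$ be rational with $0<\eta<(L^d)^{1/d}/d$. Let $m$ be large and divisible. Then for general $z\in Z$ there is a nonempty linear system in $|mL|$ whose base locus has a component $Z'\ni z$ along which every member has multiplicity at least $m\eta$.*

*Proof.* Put $s=m\eta$. Let $T\subset Z$ be a smooth affine open subset with étale coordinates, and let $\Delta\subset Z\times T$ be the diagonal. For $0\le j\le d$, let $V_j\subset H^0(mL)\otimes\mathcal O(T)$ consist of the sections of order greater than $js$ along $\Delta$. Since $h^0(mL)>\binom{ds+d}d$, linear algebra over $\mathbb C(T)$ gives $V_d\ne0$.

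Choose components $Y_j$ of the base loci of the $V_j$ such that $\Delta\subset Y_0\subset\dots\subset Y_d$. Their dimensions lie between $d$ and $2d-1$. So $Y_j=Y_{j+1}=:Y$ for some $j$.

Let $\sigma\in V_{j+1}$. Its derivatives of order at most $s$ in the $T$-directions lie in $V_j$, so they vanish on $Y$. Since $Y$ dominates $Z$, the $T$-directions surject onto the normal space of $Y$ at a general point. Hence $\sigma$ has order greater than $s$ along $Y$.

Now take a general point $(z,t)\in Y$ and restrict $V_{j+1}$ to $Z\times\{t\}$. The component of $Y_t$ through $z$ is the required $Z'$. ∎

**Lemma 6.4.** *There is a chain of subvarieties $X=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_s=\{x\}$, with $x\in X^\circ$, that has the following properties. For $i<s$ put $d_i=\dim Z_i$ and $\nu_i=(L^{d_i}\cdot Z_i)^{1/d_i}$.*

1. *For $0<i<s$, the variety $Z_i$ is an lc centre of $(X,D_i)$, where $D_i\sim_{\mathbb Q}t_iL$ is effective and $t_i\le2n^2\sum_{j<i}\nu_j^{-1}$.*
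2. *One has $\min_{i<s}\nu_i\le2n\varepsilon$.*

*Proof.* Start with $D_0=0$ and $t_0=0$. Suppose that $Z_i$ and $D_i$ have been constructed, and that $Z_i$ has positive dimension and meets $X^\circ$.

If $i=0$, put $E^\circ=X_{\rm sm}$. Otherwise take a divisor of log discrepancy zero with centre $Z_i$ on a log resolution of $(X,D_i)$. Let $E^\circ$ be its open part away from the other components of the crepant boundary. Choose an open set $U_i\subset X$ meeting $Z_i$ such that, over $U_i$:

- $X$ and $Z_i$ are smooth, and $(X,D_i)$ is lc;
- $E^\circ\to Z_i$ is surjective.

If $i>0$, we also require that $U_i\subset U_{i-1}$, and that the base locus of the system $\mathcal M_{i-1}$ from the previous step equals $Z_i$ on $U_i$.

Choose a rational number $\eta_i$ with $\nu_i/(2n)\le\eta_i<\nu_i/d_i$. Apply Lemma 6.3 at a general point of $Z_i\cap U_i$ lying in $X^\circ$. We obtain a linear system $\mathcal M_i\subset|mL|_{Z_i}|$ and a subvariety $Z_{i+1}=Z'$. For large $m$, the preimage of $\mathcal M_i$ in $|mL|$ restricts onto $\mathcal M_i$ and has the same base locus. Let $\mathfrak b$ be its base ideal.

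Let $c\ge0$ be the lc threshold of $\mathfrak b$ with respect to $(X,D_i)$ at the generic point of $Z_{i+1}$. A divisor computing this threshold has centre $Z_{i+1}$, because $\mathfrak b$ cuts out $Z_{i+1}$ set-theoretically there. Take a point of $E^\circ$ over a general point of $Z_{i+1}$. At this point, $\mathfrak b\mathcal O_{E^\circ}$ has order at least $m\eta_i$, and $(E^\circ,\mathfrak b^c)$ is lc by adjunction. Hence $cm\eta_i\le n$.

Let $D_{i+1}$ be $D_i$ plus $c$ times the average of many general members of the lifted system. Then $Z_{i+1}$ is an lc centre of $(X,D_{i+1})$, and $t_{i+1}-t_i=cm\le2n^2/\nu_i$. This constructs the chain and proves (1).

The final point $x$ lies in all the $U_i$. Let $C$ be a curve through $x$, and let $i$ be maximal with $C\subset Z_i$. Near $x$, the base locus of $\mathcal M_i$ is $Z_{i+1}$. So some member of $\mathcal M_i$ does not contain $C$. That member has multiplicity at least $m\eta_i$ at $x$. Hence $L\cdot C\ge\eta_i\operatorname{mult}_xC$. Thus $\varepsilon\ge\min_i\eta_i$, which proves (2). ∎

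### Proof of Theorem B

Take the chain of Lemma 6.4 and put
$$\theta_{-1}=\frac1{a\varepsilon},\qquad\theta_i=\frac{\nu_i}{\varepsilon}\quad(0\le i<s),\qquad\mu_i=\min_{-1\le j\le i}\theta_j.$$
We must show that $\mu_{-1}\le c_n$.

Fix $0\le i<s$ and a resolution $F\to Z_i$. A very general point of $F$ maps to $X^\circ$, so $L|_F$ has Seshadri constant at least $\varepsilon$ there. In particular $\theta_i\ge1$.

Put $\lambda=\lceil a+t_i\rceil$. The divisor $\lambda L|_F$, with $\Sigma$ the support of the fractional part of $L|_F$, satisfies the hypotheses of Proposition 5.1. Indeed, (a) follows from Lemma 6.1. For $i>0$, (b) follows from Lemma 6.2. For $i=0$, it holds because $\Sigma$ is exceptional over $X$ and $aL-K_X$ is pseudo-effective.

Put $e=48n^32^n$. The proposition gives
$$\big((n+5)\theta_i\big)^{-e}\le\lambda\varepsilon\le2a\varepsilon+t_i\varepsilon\le\frac2{\theta_{-1}}+\sum_{0\le j<i}\frac{2n^2}{\theta_j}\le\frac{2n^3}{\mu_{i-1}}.$$

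Suppose that $\mu_i\le u$, where $u\ge2n+5$. Then either $\mu_{i-1}\le u$ or $\theta_i\le u$. In the second case the last display gives $\mu_{i-1}\le u^{2e+3}$. So this bound holds in both cases. By Lemma 6.4(2), $\mu_{s-1}\le2n$. Since $s\le n$, descending induction gives
$$\mu_{-1}\le(2n+5)^{(2e+3)^n}\le c_n.$$

The volume bound follows from $L^n\ge\varepsilon^n$. Finally, let $m>2nac_n$, so that $m\varepsilon>2n$. Let $\pi\colon\tilde X\to X$ be a log resolution of $(X,L)$. Blow up any two distinct points of a very general subset of $\tilde X$, with exceptional divisors $E_1$ and $E_2$. The class $m\pi^*L-nE_1-nE_2$ is the average of two nef and big classes. By vanishing, $K_{\tilde X}+\lceil m\pi^*L\rceil$ separates the two points, so it defines a birational map. Its sections push forward to sections of $K_X+mL$. ∎

**Proof of Corollary C.** Apply Theorem B with $a=1$. For (1) use the canonical model with $L=K$. For (2) use the anticanonical model with $L=-K$. For (3) use $X$ itself. ∎

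## 7. Finite groups

By the Jordan–Schur theorem [CR, §36], every finite subgroup of $\mathrm{GL}_m(\mathbb C)$ has an abelian subgroup of index at most
$$j(m)=(\sqrt{8m}+1)^{2m^2}.$$
Applying this directly to an anticanonical system would cost a third exponential. The next lemma avoids that loss. Polynomial bounds of this kind go back to Szabó [Sz]. Our proof imitates the infinitesimal rigidity theory of frameworks.

**Lemma 7.1.** *Let $U$ be a finite-dimensional complex vector space. Let $\mathcal C\subset U$ be an irreducible closed cone of dimension $q\ge2$ and degree at most $\Delta$ that spans $U$. Then every finite group $G\subset\mathrm{GL}(U)$ preserving $\mathcal C$ has an abelian subgroup of index at most $\Delta^{6q^2}2^{22q^5}$.*

*Proof.* A $G$-invariant Hermitian form gives an antilinear isomorphism $U\to U^*$. The image $\mathcal C'$ of $\mathcal C$ is a $G$-invariant algebraic cone of the same dimension and degree, and it spans $U^*$. Let $\mathbf H\supset G$ be the algebraic subgroup of $\mathrm{GL}(U)$ preserving both cones. Consider the $\mathbf H$-invariant maps
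$$\gamma_l\colon(\mathcal C\times\mathcal C')^l\to\mathbb C^{l^2},\qquad(x_i,y_i)_{i\le l}\mapsto(\langle x_i,y_j\rangle)_{i,j\le l}.$$
Let $\mathcal K_l$ be the kernel of $d\gamma_l$ at a general point.

For $l\ge q$, general points $y_1,\dots,y_l$ of $\mathcal C'$ span the cotangent space of $\mathcal C$ at a general point, and symmetrically. So the forgetful map $\mathcal K_{l+1}\to\mathcal K_l$ is injective. Since $\dim\mathcal K_q\le2q^2$, this map is bijective for some $l$ with $q\le l\le q+2q^2$. Fix such an $l$ and a general point $p=(x_i,y_i)_{i\le l}$.

We claim that $\operatorname{Lie}\mathbf H\to\mathcal K_l$ is bijective. Let $(\xi_i,\eta_i)_{i\le l}\in\mathcal K_l$. For general $(x,y)\in\mathcal C\times\mathcal C'$, this vector has a unique extension $(\xi,\eta)$ to $\mathcal K_{l+1}$. The vector $\xi\in T_x\mathcal C$ is determined by the equations $\langle\xi,y_j\rangle+\langle x,\eta_j\rangle=0$. So it depends only on $x$. Similarly, $\eta$ depends only on $y$. Moreover,
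$$\langle\xi(x),y\rangle+\langle x,\eta(y)\rangle=0.$$
Let $y$ run through a general basis of $U^*$ contained in $\mathcal C'$. We find that $\xi(x)=Tx$ for a linear map $T$. Since both cones span, the equations above and their symmetric counterparts give
$$\eta(y)=-T^*y,\qquad\eta_j=-T^*y_j,\qquad\xi_i=Tx_i.$$
The linear vector fields defined by $T$ are tangent to both cones, so $T\in\operatorname{Lie}\mathbf H$. This proves surjectivity. If $T\in\operatorname{Lie}\mathbf H$ maps to zero, then uniqueness of the extension gives $Tx=0$ for general $x\in\mathcal C$, so $T=0$.

Thus $\dim\mathbf H=\dim\mathcal K_{l+1}\le2q^2$, and the stabiliser of $p$ is finite. For general $(x,y)$, the stabiliser of $(p,x,y)$ is therefore trivial. The orbit of this point lies in a fibre of $\gamma_{l+1}$. Along the orbit, the tangent spaces of the fibre have dimension $\dim\mathbf H$. So distinct components of $\mathbf H$ give distinct irreducible components of the fibre. Since $l+1\le3q^2$, Bézout's inequality gives
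$$[\mathbf H:\mathbf H^\circ]\le\Delta^{2(l+1)}2^{(l+1)^2}\le\Delta^{6q^2}2^{9q^4}.$$

The group $G\cap\mathbf H^\circ$ lies in a maximal compact subgroup of $\mathbf H^\circ$. This compact group is connected and has real dimension at most $2q^2$. The image of $G\cap\mathbf H^\circ$ in its adjoint representation has an abelian subgroup of index at most $j(2q^2)$. The preimage of that subgroup in $G\cap\mathbf H^\circ$ is nilpotent. A finite nilpotent subgroup of a compact Lie group normalises a maximal torus [BS], and here the Weyl group has order at most $(2q^2)!$. So $G\cap\mathbf H^\circ$ has an abelian subgroup of index at most
$$j(2q^2)\,(2q^2)!\le2^{16q^5+4q^3}.$$
Finally, $16q^5+9q^4+4q^3\le22q^5$. ∎

Put $B_n=2^{2^{16n^2}}$, so that $B_{n-1}^2\le B_n$. We use the following elementary fact. Suppose that the algebraic closure of $\mathbb Q$ in $k$ has degree $\kappa$. If a root of unity of order $e$ has degree at most $m$ over $k$, then Euler's function satisfies $\varphi(e)\le m\kappa$. Hence
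$$e\le2m^2\kappa^2.\tag{7.1}$$

**Lemma 7.2.** *Let $X$ be a Fano $n$-fold with canonical singularities over a field $k$ of characteristic zero, with $(-K_X)^n\le(n+1)^n$. Let $G\subset\mathrm{Aut}(X)$ be finite.*

1. *If $k=\mathbb C$, then $G$ has an orbit of length at most $B_n$ on every projective $G$-variety that is $G$-birational to $X$.*
2. *If $\kappa$ is finite, then $|G|\le B_n\kappa^{4n}$.*

*Proof.* Put $m=2nc_n$ and $\Delta=c_n^{2n}$. Then
$$(-mK_X)^n\le\Delta,\qquad2^{22(n+1)^5}\le\Delta,\qquad\Delta^{32n^2}\le B_n.$$
By the Lefschetz principle, we may apply the results proved over $\mathbb C$. By Corollary C, $|-mK_X|$ maps $X$ birationally onto a variety of degree at most $\Delta$. So $G$ acts faithfully on $H^0(-mK_X)$, and this space has dimension at most $\Delta+n\le2\Delta$. Apply Lemma 7.1 to the cone over the image, with $q=n+1$. We obtain an abelian subgroup $G_0\subset G$ of index at most $\Delta^{25n^2}$.

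Over $\bar k$, choose $G_0$-eigenvectors $s_0,\dots,s_n\in H^0(-mK_X)$ such that the functions $f_i=s_i/s_0$ for $1\le i\le n$ are algebraically independent. Then
$$[\bar k(X):\bar k(f_1,\dots,f_n)]\le(-mK_X)^n\le\Delta.$$

(1) The group $G_0$ multiplies each $f_i$ by constants. So it preserves the lexicographic monomial valuation of $\mathbb C(f_1,\dots,f_n)$. This valuation has at most $\Delta$ extensions to $\mathbb C(X)$, and each has residue field $\mathbb C$. On any projective $G$-model, their centres form a nonempty $G_0$-invariant set of at most $\Delta$ closed points. Thus $G$ has an orbit of length at most $\Delta^{25n^2+1}$.

(2) The subgroup of $G_0$ fixing all the $s_i$ has order at most $\Delta$. The eigenvalues of elements of $G_0$ have degree at most $2\Delta$ over $k$. By (7.1), the character of each $s_i$ has order at most $8\Delta^2\kappa^2$. Hence
$$|G|\le\Delta^{25n^2+1}(8\Delta^2\kappa^2)^{n+1}\le\Delta^{32n^2}\kappa^{4n}.\qquad∎$$

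**Lemma 7.3.** *Let $X$ be a klt Fano $n$-fold over a field $k$ of characteristic zero, with $(-K_X)^n>(n+1)^n$. Let $G\subset\mathrm{Aut}(X)$ be finite. Then there is a $G$-invariant prime divisor $E$ over $X$ that is geometrically irreducible and geometrically rationally connected.*

*Proof.* Average a member of the system in (Q3) over $G$. This gives a $G$-invariant effective divisor $D\sim_{\mathbb Q}-\lambda K_X$ over $k$, with $\lambda<1$, such that $(X,D)$ is not lc. We now use the standard tie-breaking argument.

Take an equivariant log resolution $\mu\colon Y\to X$. Group the geometric components of the exceptional locus and of the strict transform of $D$ into orbits under $G\times\mathrm{Gal}(\bar k/k)$. Let $E_1,\dots,E_r$ be the sums over these orbits. After blowing up strata, each $E_i$ is smooth. Write
$$\mu^*(-K_X)\sim_{\mathbb Q}\Theta+\sum p_iE_i,$$
with $\Theta$ ample and all $p_i>0$. The $p_i$ can be varied in an open set, and we choose them general. Represent $\Theta$ by a general invariant divisor with small coefficients.

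For small $\eta>0$, let $D'$ be the multiple of $D+\eta\,\mu_*(\Theta+\sum p_iE_i)$ for which $(X,D')$ is lc but not klt. Then $-(K_X+D')$ is ample. In the crepant pull-back $D'_Y$, exactly one of the $E_i$ has coefficient one, and all other coefficients are smaller. Call this divisor $E$.

Write $-\lfloor D'_Y\rfloor=Q-E$, where $Q$ is effective and exceptional and has no component in common with $E$. By vanishing, $k=H^0(Y,Q)\to H^0(E,Q|_E)$ is surjective. So $E$ is geometrically connected. Being smooth, it is geometrically irreducible. It is the only divisor of log discrepancy zero for $(X,D')$.

Now work over $\bar k$. By [BCHM], there is a birational morphism $\pi\colon X'\to X$ that extracts only $E$, with $-E$ relatively ample. If $E$ is a divisor on $X$, take $X'=X$. Write $\pi^*(K_X+D')=K_{X'}+E+D''$. The pair $(X',E+D'')$ is plt. If $X'=X$, it is log Fano. Otherwise, for small $\tau>0$, the divisor
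$$-(K_{X'}+E+(1-\tau)D'')=-\pi^*(K_X+(1-\tau)D')-\tau A_X(E)E$$
is ample. In both cases, adjunction gives $E$ the structure of a klt log Fano pair. So $E$ is rationally connected [Zha]. ∎

### Proof of Theorem A(1)

We first prove by induction on $n$ that a finite group $G$ acting on a complex projective rationally connected $n$-fold $X$ has an orbit of length at most $B_n$. This is clear for $n=0$. We may assume that $X$ is smooth and that the action is faithful. Run a $G$-minimal model program $X\dashrightarrow X'\to S$.

Suppose that $\dim S>0$. By induction, a subgroup $G_1$ of index at most $B_{n-1}$ fixes a point of $S$. By (Q4), $G_1$ preserves a rationally connected proper subvariety of $X$. By induction again, $G$ has an orbit of length at most $B_{n-1}^2\le B_n$.

Suppose that $S$ is a point, so that $X'$ is a terminal Fano variety. If $(-K_{X'})^n\le(n+1)^n$, apply Lemma 7.2(1). Otherwise, the centre of the divisor in Lemma 7.3 is a $G$-invariant rationally connected proper subvariety of $X'$. Then (Q4) and induction give the required orbit.

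Now let $G\subset\mathrm{Bir}(X)$ be as in the theorem. By the Lefschetz principle we may take $k=\mathbb C$. Regularise the action on a smooth projective model. A subgroup of index at most $B_n$ fixes a point, and it acts faithfully on the tangent space there. So $G$ has an abelian subgroup of index at most $B_n\,j(n)\le B_n^2$.

By the Chermak–Delgado theorem [Is, Theorem 1.41], a finite group with an abelian subgroup of index $i$ has a characteristic abelian subgroup of index at most $i^2$. Since $B_n^4\le2^{2^{18n^2}}$, the assertion follows. ∎

### Proof of Theorem A(2)

We prove $|G|\le B_n\kappa^{4n}$ by induction on $n$, for all fields at once. The case $n=0$ is trivial. Replacing $k$ by the function field of a geometrically integral $k$-variety does not change $\kappa$. By regularisation and the equivariant minimal model program, we may assume that $X\to S$ is a $G$-Mori fibre space over $k$.

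Suppose that $i=\dim S>0$. Apply induction to the action on $S$, and to the action of its kernel on the generic fibre. This gives
$$|G|\le B_iB_{n-i}\kappa^{4n}\le B_n\kappa^{4n}.$$

Suppose that $X$ is Fano. By Lemma 7.2(2), we may assume that $(-K_X)^n>(n+1)^n$. Let $E$ be the divisor of Lemma 7.3. The kernel of $G\to\mathrm{Bir}(E)$ acts faithfully on the conormal line at the generic point of $E$. So it is a group of roots of unity in $k(E)$, and by (7.1) it has order at most $2\kappa^2$. By induction,
$$|G|\le2\kappa^2B_{n-1}\kappa^{4n-4}\le B_n\kappa^{4n}.\qquad∎$$

## References

- [AI] F. Ambro, A. Ito, *Successive minima of line bundles*, arXiv:1901.09341.
- [AS] U. Angehrn, Y.-T. Siu, *Effective freeness and point separation for adjoint bundles*, Invent. Math. 122 (1995).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
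- [BDY] P. Bie, P. Du, Z. Yu, *The minimum canonical volume of threefolds of general type*, arXiv:2611.12786.
- [Bi1] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019).
- [Bi2] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).
- [Bi3] C. Birkar, *Geometry of polarised varieties*, Publ. Math. IHÉS 137 (2023).
- [BJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).
- [BM] E. Bierstone, P. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988).
- [BN] G. Binyamini, D. Novikov, *Complex cellular structures*, Ann. of Math. 190 (2019).
- [BS] A. Borel, J.-P. Serre, *Sur certains sous-groupes des groupes de Lie compacts*, Comment. Math. Helv. 27 (1953).
- [CEW] M. Chen, L. Esser, C. Wang, *On explicit birational geometry for minimal n-folds of canonical dimension n−1*, arXiv:2201.08966.
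- [Ch] M. Chen, *On minimal 3-folds of general type with maximal pluricanonical section index*, Asian J. Math. 22 (2018).
- [CL] M. Chen, H. Liu, *A lifting principle for canonical stability indices of varieties of general type*, arXiv:2310.00651.
- [CPP] I. Cheltsov, A. Pinardin, Yu. Prokhorov, *Simple subgroups of the real space Cremona group*, arXiv preprint, November 2025.
- [CR] C. Curtis, I. Reiner, *Representation theory of finite groups and associative algebras*, Interscience, 1962.
- [EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995).
- [ETW] L. Esser, B. Totaro, C. Wang, *Varieties of general type with doubly exponential asymptotics*, arXiv:2109.13383.
- [FH] O. Fujino, K. Hashizume, *Adjunction and inversion of adjunction*, Nagoya Math. J. 249 (2023); arXiv:2105.14531.
- [Fu] K. Fujita, *Optimal bounds for the volumes of Kähler–Einstein Fano manifolds*, Amer. J. Math. 140 (2018).
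- [Han] J. Han, *A linear bound for Fujita's freeness conjecture*, arXiv:2609.01574.
- [Hau] O. Haution, *Essential p-dimension and Chern numbers*, arXiv:2608.08877.
- [HM] C. Hacon, J. McKernan, *Boundedness of pluricanonical maps of varieties of general type*, Invent. Math. 166 (2006).
- [Is] I. M. Isaacs, *Finite group theory*, Amer. Math. Soc., 2008.
- [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.
- [La] R. Lazarsfeld, *Positivity in algebraic geometry I, II*, Springer, 2004.
- [Li] Y. Liu, *The volume of singular Kähler–Einstein Fano varieties*, Compos. Math. 154 (2018).
- [Mo] J. Moraga, *Cluster type varieties*, arXiv:2602.23584.
- [Pr1] Yu. Prokhorov, *Simple finite subgroups of the Cremona group of rank 3*, J. Algebraic Geom. 21 (2012).
- [Pr2] Yu. Prokhorov, *Equivariant minimal model program*, Russian Math. Surveys 76 (2021).
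- [PS1] Yu. Prokhorov, C. Shramov, *Jordan property for Cremona groups*, Amer. J. Math. 138 (2016); arXiv:1211.3563.
- [PS2] Yu. Prokhorov, C. Shramov, *Jordan property for groups of birational selfmaps*, Compos. Math. 150 (2014).
- [PS3] Yu. Prokhorov, C. Shramov, *Jordan constant for Cremona group of rank 3*, Mosc. Math. J. 17 (2017).
- [Se] J.-P. Serre, *A Minkowski-style bound for the orders of the finite subgroups of the Cremona group of rank 2 over an arbitrary field*, Mosc. Math. J. 9 (2009).
- [Sz] E. Szabó, *Bounding automorphism groups*, Math. Ann. 304 (1996).
- [Ta] S. Takayama, *Pluricanonical systems on algebraic varieties of general type*, Invent. Math. 165 (2006).
- [Ts] H. Tsuji, *Pluricanonical systems of projective varieties of general type II*, Osaka J. Math. 44 (2007).
- [XZ] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. 9 (2021); arXiv:2005.08303.
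- [Ya] E. Yasinsky, *The Jordan constant for Cremona group of rank 2*, Bull. Korean Math. Soc. 54 (2017).
- [Za] A. Zaitsev, *Finite subgroups of Cremona group of rank 3 over the field of rational numbers*, arXiv:2602.06162.
- [Zha] Q. Zhang, *Rational connectedness of log Q-Fano varieties*, J. Reine Angew. Math. 590 (2006).
- [Zhu] Z. Zhuang, *Optimal destabilizing centers and equivariant K-stability*, Invent. Math. 226 (2021); arXiv:2004.09413.
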